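\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[paper=a4paper,margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\title{An Exact Replacement Rule and the Uniqueness of Solitary Water Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A solitary wave on water of unit depth has an amplitude $A$, a speed $V$ and a mean width $L$. The replacement rule of Zong and Ludu relates such parameters heuristically, for model equations. We give an exact rule for the full irrotational Euler equations, valid at every amplitude. It shows that there is exactly one solitary wave for each value of $A/V^2$ in $(0,1/2]$. Hence $A$, $V$ and $L$ are single-valued functions of this ratio, the known branch contains every smooth solitary wave, and the wave of greatest height is unique. Every solitary wave satisfies $\pi A/8<V^2-1<A$ and $\sqrt3/4<L\sqrt{V^2-1}<6V^2$, where the bound $V^2-1<A$ is classical. The method also shows that the Whitham equation has only one highest solitary wave.
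\end{abstract}

\section{Introduction}

The speed of a linear water wave is fixed by its wavelength. For a nonlinear wave the amplitude enters as well, and one asks for a nonlinear dispersion relation (NLDR) between amplitude, speed and width. Ludu and Kevrekidis \cite{LK} proposed to find it by replacing derivatives with ratios of these parameters. Zong and Ludu \cite{ZL} developed this into a Replacement Rule (RR) for shallow water. They applied it to the KdV, Camassa--Holm and BBM equations, and to the measured speeds of solitary waves. Their rule comes with no error bound. It also presupposes that a relation exists, that is, that the waves form a single one-parameter family.

For the Euler equations, which these models approximate, that presupposition has been an open problem. Amick and Toland \cite{AT} constructed a connected set of solitary waves leading from the uniform flow to a wave of greatest height, whose crest is a corner of $120^\circ$ \cite{AFT}. Every smooth solitary wave is supercritical, symmetric, and monotone on each side of its crest \cite{CS,KLW}. Uniqueness is known near the critical uniform flow (see \cite{W}), while Plotnikov \cite{P} proved that the speed does not in general determine the wave. Starr \cite{St}, and Keady and Pritchard \cite{KP}, bounded the speed from above in terms of the amplitude. Lokharu and Weber \cite{LW} recently proved that the Froude number is below $1.3451$, and they note that it is not known whether other branches of solitary waves exist. We show that there are none.

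We consider two-dimensional irrotational gravity waves over a flat bed. Lengths are measured in units of the undisturbed depth $h$, and the speed $V$ in units of $\sqrt{gh}$. For a wave with elevation $\eta$ put
\[
A=\max\eta,\qquad L=\frac1A\int\eta\,dx,\qquad s=\sqrt{1-2A/V^2}.
\]
By Bernoulli's law, $sV$ is the fluid speed at the crest in the frame of the wave, so $s=0$ means a wave of greatest height. Waves are centred at their crests. The precise definition is in Section 2.

\begin{theorem}\label{T1}
For each $s\in[0,1)$ there is exactly one solitary wave.
\end{theorem}

\begin{theorem}\label{T2}
Every solitary wave satisfies
\begin{gather}
\max\Bigl\{\frac\pi8,\;V^2\Bigl(\frac{1+s}2\Bigr)^3\Bigr\}\,A<V^2-1<A,\label{speed}\\
\frac{\sqrt3}{4}<L\sqrt{V^2-1}<6V^2 .\label{width}
\end{gather}
\end{theorem}

\begin{theorem}\label{T3}
For each $A\in(0,1/3]$ there is exactly one solitary wave of amplitude $A$.
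\end{theorem}

Theorem \ref{T1} says that the NLDR exists. Since $2A\le V^2<1+A$ forces $V^2<2$, Theorem \ref{T2} says that the scaling $V^2-1\asymp A\asymp L^{-2}$ holds with absolute constants up to the highest wave. The existence statements and the upper bound in \eqref{speed} are known. To our knowledge the uniqueness statements and the other bounds are new.

The closest methods come from nonlocal Schr\"odinger equations. Frank, Lenzmann and Silvestre \cite{FLS}, following Cabr\'e and Sire \cite{CaS}, use a Hamiltonian identity to show that a radial solution of a linear equation with monotone potential is zero if it vanishes at the centre. Su, Zhang and Zhang \cite{SZZ} compare two solutions of a mixed local and nonlocal equation through a Hamiltonian identity, a Gram inequality and a bound on the peak. Our proof has the same outline. What makes it work for a free boundary is the comparison inequality of Lemma \ref{L2}. For periodic waves, a computer-assisted uniqueness proof for the extreme wave in deep water is due to Kobayashi \cite{Ko}.

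\section{The Exact Replacement Rule}

Write $\mu=V^2$, $\eps=\mu-1$ and $H=1+A$. We work in the frame of the wave and measure fluid velocities in units of the wave speed. The complex potential $f=\varphi+i\psi$ maps the fluid onto the strip $\Sigma=\{0<\psi<1\}$. The bed is $\psi=0$, the surface is $\psi=1$, and the \emph{crest line} is $\varphi=0$. Let $\zeta(f)$ be the complex velocity, and put
\[
Z=\frac1\zeta,\qquad x+iy=\int_0^fZ\,df,\qquad \eta(\varphi)=y(\varphi+i)-1,\qquad q(\varphi)=|\zeta(\varphi+i)| .
\]
A \emph{solitary wave} of speed $V>0$ is a nonconstant function $\zeta$, holomorphic in $\Sigma$ and continuous on $\overline\Sigma$, with the following properties.
\begin{enumerate}
\item[(a)] $\zeta$ is real on the bed and on the crest line, and $\zeta\to1$ uniformly as $|\varphi|\to\infty$.
\item[(b)] $\zeta\neq0$ on $\overline\Sigma\setminus\{i\}$. If $\zeta(i)=0$, then $|\zeta(f)|/|f-i|^{1/3}$ lies between two positive constants near $i$.
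\item[(c)] Bernoulli's condition $q^2=1-2\eta/\mu$ holds.
\item[(d)] $\eta$ is nonincreasing for $\varphi>0$.
\end{enumerate}
By \cite{CS,KLW}, this includes every smooth solitary wave whose surface is a graph. For a wave of greatest height, symmetry and monotonicity are part of the definition, as in \cite{AT,AFT}, and (b) expresses the Stokes corner. Indeed $(q^3)'=3\mu^{-1}\sin\theta$ on the surface, where $\theta=\arg\zeta\to\pi/6$ as $\varphi\downarrow0$. This gives (b) on the surface. It extends to the interior because $\log|\zeta|$, having a bounded conjugate, is the Poisson integral of its boundary values.

By (a), $\eta$ is even and tends to zero. We have $A=\eta(0)>0$, since $\eta\equiv0$ would give $y\equiv\psi$. Reflect $\zeta$ across the bed and apply the maximum principle to $\zeta$, and also to $Z$ when $s>0$. This gives
\begin{equation}\label{range}
\zeta(i)=s\le\zeta\le1\quad\text{on the crest line.}
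\end{equation}
On the surface $\zeta=q^2\overline Z$, so
\begin{equation}\label{surf}
\Im Z=\eta',\qquad \Im\zeta=-q^2\eta' .
\end{equation}

The rule replaces integrals of derivatives along the surface by averages beneath the crest. We write $\av g=\int_0^1g(i\psi)\,d\psi$.

\begin{lemma}[Exact RR]\label{L1}
Let $G$ be holomorphic in $\Sigma$, continuous on $\overline\Sigma\setminus\{i\}$ and real on the bed. Suppose that $G=o(|f-i|^{-1})$ at $i$, that $\Re G$ is integrable on the crest line, and that $G$ tends uniformly to a constant $G_\infty$ as $\varphi\to+\infty$. Then
\[
\int_0^\infty\Im G(\varphi+i)\,d\varphi=G_\infty-\av{\Re G}.
\]
\end{lemma}

\begin{proof}
Take the imaginary part of Cauchy's theorem on $(0,R)\times(0,1)$ with a small quarter disc at $i$ removed. The contribution of the arc vanishes with its radius. Then let $R\to\infty$.
\end{proof}

\paragraph{One wave.} Taking $G=Z$ and $G=\zeta$ and using \eqref{surf}, we get
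\begin{equation}\label{mom}
\av Z=H,\qquad \av\zeta=1-A+A^2/\mu .
\end{equation}
These are the classical mass flux and flow force identities \cite{KP}. Next put
\[
N(\varphi)=\tanh\frac{\pi\varphi}2,\qquad S(\varphi)=\frac12N'(\varphi)=\frac\pi4\operatorname{sech}^2\frac{\pi\varphi}2 .
\]
The function $G=(\zeta-s)\tanh(\pi f/2)$ is imaginary on the crest line and equals $(\zeta-s)/N$ on the surface. Hence
\begin{equation}\label{crest}
\int_0^\infty\frac{q^2}{N}\,|\eta'|\,d\varphi=1-s .
\end{equation}

We also need the flow on the bed. A bounded harmonic function that is $0$ on the bed and $g$ on the surface has $\psi$-derivative $S*g$ on the bed. This follows by differentiating the Poisson kernel $\frac12\sin\pi\psi/(\cosh\pi\varphi+\cos\pi\psi)$. Apply this to the imaginary parts of $\int_0^f(Z-1)\,df$ and $\int_0^f(1-\zeta)\,df$. Both tend to zero at infinity, so by \eqref{surf} their surface values are $\eta$ and $\eta-\eta^2/\mu$. With $m=S*\eta>0$ we obtain
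\begin{equation}\label{bed}
Z=1+m,\qquad \zeta=1-m+\mu^{-1}S*\eta^2\qquad\text{on the bed.}
\end{equation}
Since $Z\zeta=1$, it follows that
\begin{equation}\label{var}
S*\eta^2=\frac{\mu m^2}{1+m},\qquad \sigma^2:=S*\eta^2-m^2=\frac{m^2(\eps-m)}{1+m}.
\end{equation}
Related devices are the integral equation of Byatt-Smith \cite{BS} and the flow force flux function of \cite{KLW}. The number $\sigma^2(\varphi)$ is the variance of $\eta$ under the probability density $S(\varphi-\cdot)$. It is positive because $\eta$ is not constant. Therefore
\begin{equation}\label{meps}
0<m<\eps\quad\text{on }\mathbb R .
\end{equation}

\paragraph{Two waves.} We now apply the rule to two waves at once, on the same strip.

\begin{lemma}\label{L2}
Let two solitary waves have $\mu_2\le\mu_1$, with $s_1,s_2$ both positive or both zero. Then
\begin{equation}\label{comp}
I:=\av{\frac{(Z_1-Z_2)^2}{Z_2}}\le\frac{A_1(\mu_1-\mu_2)^2}{3\mu_1\mu_2}+\frac{\mu_2(s_1^2-s_2^2)^2}{4s_1^2},
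\end{equation}
where the last term is read as $0$ if $s_1=s_2=0$.
\end{lemma}

\begin{proof}
Let $G=(Z_1-Z_2)^2/Z_2$. By (b), $G=O(|f-i|^{-1/3})$ at $i$. Lemma \ref{L1} gives $I=-\int_0^\infty\Im G(\varphi+i)\,d\varphi$.

On the surface, $G=q_2^2Z_1^2\overline{Z_2}-2Z_1+Z_2$. For any two complex numbers,
\[
\Im(Z_1^2\overline{Z_2})=2\Im Z_1\,\Re(Z_1\overline{Z_2})-|Z_1|^2\Im Z_2 .
\]
Put $\rho=q_2/q_1$, which is bounded by (a) and (b). For $\varphi>0$, \eqref{surf} and (d) give
\begin{align*}
-\Im G&=2|\eta_1'|\bigl(q_2^2\Re(Z_1\overline{Z_2})-1\bigr)+(\rho^2-1)\eta_2'\\
&\le2|\eta_1'|(\rho-1)+(\rho^2-1)\eta_2' .
\end{align*}
To remove $\eta_2'$, let $D=(q_2^2-q_1^2)^2/q_1^2=q_1^2(\rho^2-1)^2$. Then
\[
D'=2(\rho^2-1)(q_2^2)'-(\rho^4-1)(q_1^2)' .
\]
By Bernoulli's condition, $(q_j^2)'=-2\eta_j'/\mu_j$. With $\kappa=\mu_2/\mu_1\le1$ we therefore have
\begin{equation}\label{point}
-\Im G\le\Bigl[2(\rho-1)-\frac\kappa2(\rho^4-1)\Bigr]|\eta_1'|-\frac{\mu_2}4D' .
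\end{equation}
The bracket is concave in $\rho$ and is largest at $\rho=\kappa^{-1/3}$. So it is at most
\[
\frac32\kappa^{-1/3}+\frac\kappa2-2\le\frac{(1-\kappa)^2}{3\kappa}.
\]
This last inequality holds because both sides and their first derivatives vanish at $\kappa=1$, and their second derivatives satisfy $\frac23\kappa^{-7/3}\le\frac23\kappa^{-3}$ on $(0,1]$.

Now integrate \eqref{point}. We have $\int_0^\infty|\eta_1'|\,d\varphi=A_1$ and $D(\infty)=0$. If $s_1>0$, then $D(0)=(s_1^2-s_2^2)^2/s_1^2$. If $s_1=s_2=0$, then $D(0+)=0$ because $\rho$ is bounded.
\end{proof}

\section{Examples}

We apply the rule first to one wave, which proves Theorem \ref{T2}, and then to two waves, which proves Theorems \ref{T1} and \ref{T3}. The last example is a model equation.

\subsection{Speed and Amplitude}

By \eqref{mom},
\begin{equation}\label{v}
v^2:=\av{(\zeta-1/H)^2Z}=\av\zeta-\frac1H=\frac{A^2(A-\eps)}{\mu H}.
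\end{equation}
Since $\zeta$ is not constant, $\eps<A$. This is the classical bound of \cite{St,KP}.

For the lower bounds let $m_0=m(0)$. Integration by parts and \eqref{var} give
\begin{equation}\label{m0}
m_0=\int_0^\infty N|\eta'|\,d\varphi,\qquad \frac{\mu m_0^2}{2(1+m_0)}=\int_0^\infty N\eta\,|\eta'|\,d\varphi .
\end{equation}
The weights in \eqref{crest} and \eqref{m0} are reciprocal, so the Cauchy--Schwarz inequality eliminates the unknown profile. The first identity in \eqref{m0} yields
\[
m_0(1-s)\ge\Bigl(\int_0^A\sqrt{1-2t/\mu}\,dt\Bigr)^2\ge\frac{A^2(1+s)^2}4,
\]
because the integrand is concave. The second, together with $2A\le\mu$, yields
\[
\frac{\mu m_0^2}2(1-s)>\Bigl(\int_0^A\sqrt{t(1-2t/\mu)}\,dt\Bigr)^2\ge\Bigl(\int_0^A\sqrt{t(1-t/A)}\,dt\Bigr)^2=\frac{\pi^2A^3}{64}.
\]
Since $A=\mu(1-s)(1+s)/2\ge\mu(1-s)/2$, we conclude that
\begin{equation}\label{mlow}
m_0\ge\mu A\Bigl(\frac{1+s}2\Bigr)^3,\qquad m_0>\frac{\pi A}8 .
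\end{equation}
As $\eps>m_0$ by \eqref{meps}, this proves \eqref{speed}. The two sides of \eqref{speed} differ by $O(A^2)$ as $A\to0$.

\subsection{Width}

In this subsection, single integrals are over $\mathbb R$. Write $\eta(t)=\int\eta'(\tau)\mathbf 1_{t>\tau}\,d\tau$. Under the density $S(\varphi-\cdot)$, the step function $\mathbf 1_{t>\tau}$ has standard deviation $\frac12\operatorname{sech}(\pi(\varphi-\tau)/2)$, whose integral in $\varphi$ is $1$. Minkowski's inequality therefore gives
\begin{equation}\label{sig}
\int\sigma\,d\varphi\le\int|\eta'|\,d\varphi=2A .
\end{equation}
The function $m$ is continuous and tends to zero, so $\max m<\eps$. By \eqref{var}, $\sigma$ is then at least a positive multiple of $m$. Thus $M_1=\int\eta\,d\varphi=\int m\,d\varphi$ and $M_2=\int\eta^2\,d\varphi$ are finite.

We next derive a version of Starr's mass identity \cite{St}. By Cauchy's theorem, $\Re(Z-\zeta)$ has the same integral over the surface as over the bed. On the surface it equals $(1-q^2)x_\varphi=2\eta x_\varphi/\mu$. On the bed it is given by \eqref{bed}. Hence
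\[
AL=\int\eta\,x_\varphi\,d\varphi=\mu M_1-\tfrac12M_2 .
\]
The harmonic function $Y=y-\psi$ vanishes on the bed, equals $\eta$ on the surface, and satisfies $x_\varphi=1+Y_\psi$. Green's identity and the Cauchy--Schwarz inequality in $\psi$ give
\[
AL-M_1=\iint_\Sigma|\nabla Y|^2\ge M_2 .
\]
In both computations the terms at infinity and at the crest vanish, by (a) and (b). It follows that
\begin{equation}\label{mass}
M_1<AL<\mu M_1,\qquad M_2\le\tfrac23\eps M_1 .
\end{equation}

Since $0<(\eps-m)/(1+m)<\eps$, formula \eqref{var} gives
\[
\sqrt\eps\,\sigma\ge\frac{m(\eps-m)}{1+m}=\eps m-S*\eta^2 .
\]
Integrating and using \eqref{sig} and \eqref{mass}, we get $2A\sqrt\eps\ge\eps M_1/3$. Hence $L\sqrt\eps<6\mu$.

For the other bound, note that $\int S'=0$ and $\int S'^2/S=\pi^2\int N^2S=\pi^2/3$. So
\[
|m'(\varphi)|=\Bigl|\int S'(\varphi-t)\bigl(\eta(t)-m(\varphi)\bigr)dt\Bigr|\le\frac\pi{\sqrt3}\,\sigma(\varphi)\le\pi\sqrt{\eps/3}\;m(\varphi).
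\]
Integration gives $2m_0\le\pi\sqrt{\eps/3}\,M_1$. By \eqref{mlow} and \eqref{mass}, $L\sqrt\eps>\sqrt3/4$. This completes the proof of Theorem \ref{T2}. \qed

\subsection{Waves with the Same Crest Speed}

\emph{Existence.} We use the following known result. There is a curve of smooth, symmetric, monotone solitary waves along which $A$ and $V$ vary continuously, with $(A,V)\to(0,1)$ at one end and $s\to0$ at the other. There is also a symmetric, monotone wave with $s=0$ and a Stokes corner. This goes back to \cite{AT,AFT}. For the form with a continuous curve see \cite{HW} and \cite[Section 2.4]{CDWZ}, with zero vorticity. By the intermediate value theorem, every $s\in[0,1)$ occurs.

\emph{Uniqueness.} Take two waves with $s_1=s_2=s$, labelled so that $\mu_2\le\mu_1$. Put $b=(1-s^2)/2$, so that $A_j=b\mu_j$, and let $\Delta=A_1-A_2\ge0$. Lemma \ref{L2} becomes
\begin{equation}\label{up}
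I\le\frac{\Delta^2}{3A_2}.
\end{equation}
If $\Delta=0$, then $Z_1=Z_2$ on the crest line, and so the waves coincide.

Suppose that $\Delta>0$. On the crest line define
\[
e=\frac{\zeta_1\zeta_2-(1-b)}{b}.
\]
By \eqref{range}, $1-2b\le\zeta_1\zeta_2\le1$, so $|e|\le1$. By \eqref{mom}, $\av{Z_j}=1+A_j$ and $\av{\zeta_j}=1-(1-b)A_j$. Since $(Z_1-Z_2)\zeta_1\zeta_2=\zeta_2-\zeta_1$, we find
\[
\av{Z_1-Z_2}=\Delta,\qquad\av{(Z_1-Z_2)e}=0,\qquad\av{eZ_2}=1-(1-b)(\mu_1+\mu_2).
\]
For the rest of this proof, $A,H,\mu,\eps$ refer to the second wave. Put $X=\mu s^2=\mu-2A$ and $B=X+\eps>0$. Then $\av{eZ_2}\le1-(1+s^2)\mu=-B$. With $t=B/H$, the Cauchy--Schwarz inequality gives
\begin{align*}
\Delta^2=\av{(Z_1-Z_2)(1+te)}^2&\le I\av{(1+te)^2Z_2}\\
&\le I\,(H-2tB+t^2H)=I\,(H-B^2/H).
\end{align*}
Comparing with \eqref{up}, we obtain $B^2\le H(H-3A)$. Since $H-3A=1-2A=X-\eps$, this reads
\[
(X+\eps)^2\le(X-\eps)^2+3A(X-\eps).
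\]
Rearranging, and using $3+5s^2\ge2\sqrt{15}\,s$,
\[
\frac\eps A\le\frac{3X}{4X+3A}=\frac{6s^2}{3+5s^2}\le\frac{3s}{\sqrt{15}}\le\frac45\,s .
\]
On the other hand, \eqref{speed} and the inequality of arithmetic and geometric means give
\[
\frac\eps A>\frac18\Bigl(\frac12+\frac12+s\Bigr)^3\ge\frac{27}{32}\,s\ge\frac45\,s .
\]
This contradiction proves Theorem \ref{T1}. \qed

\subsection{Waves with the Same Amplitude}

Along the curve just cited, $A=\mu(1-s^2)/2$ starts from $0$ and takes every value in $(0,1/2)$. So only uniqueness remains to be shown in Theorem \ref{T3}.

We first claim that $k=\eps/A$ exceeds $2/3$ whenever $A\le1/3$. Since $k>\pi/8$,
\[
s^2=1-\frac{2A}{1+kA}>1-\frac2{3+\pi/8}>0.64^2 .
\]
With $b=(1-s^2)/2$ we have $1/\mu=1-kb$, so \eqref{speed} gives $k(1-kb)>(1+s)^3/8$. The left side increases with $k$ on $[0,1]$. If $k\le2/3$, it is at most $2(2+s^2)/9$, and then $(1+s)^3/(2+s^2)<16/9$. But this quotient increases with $s$ and exceeds $1.8$ at $s=0.64$. The claim follows.

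Now take two waves of amplitude $A\le1/3$. If their speeds are equal, they coincide by Theorem \ref{T1}. Otherwise let $\delta=\mu_1-\mu_2>0$. Since $s_j^2=1-2A/\mu_j>0$, Lemma \ref{L2} gives
\[
I\le\frac{A\delta^2}{\mu_1\mu_2}\Bigl(\frac13+\frac A{\mu_1-2A}\Bigr).
\]
Put
\[
g=\zeta_1\zeta_2-H^{-2}=\zeta_2(\zeta_1-1/H)+(\zeta_2-1/H)/H .
\]
By \eqref{mom}, $\av{(Z_1-Z_2)g}=A^2\delta/(\mu_1\mu_2)$. Since $\zeta_2\le1\le Z_1$ on the crest line, \eqref{v} gives
\[
\av{g^2Z_2}^{1/2}\le v_1+v_2/H\le(1+1/H)\,v_2,\qquad v_2^2=\frac{A^3(1-k_2)}{\mu_2H}.
\]
Insert these in $\av{(Z_1-Z_2)g}^2\le I\av{g^2Z_2}$, and use $\mu_1<H$ and $k_1,k_2>2/3$:
\[
1\le(1-k_2)\frac{\mu_1}H\Bigl(1+\frac1H\Bigr)^2\Bigl(\frac13+\frac A{\mu_1-2A}\Bigr)<\frac19\Bigl(\frac{2+A}{1+A}\Bigr)^2\frac{3+5A}{3-4A}.
\]
The last expression increases on $[0,1/3]$, because its logarithmic derivative is at least $-1+4/3$. At $A=1/3$ it equals $343/360<1$. This contradiction proves Theorem \ref{T3}. \qed

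\subsection{Whitham Equation}

The KdV and Camassa--Holm derivations in \cite{ZL} start from Whitham's kernel formulation. The full Whitham equation is
\[
u_t+2uu_x+K*u_x=0,\qquad \widehat K(\xi)=\sqrt{\tanh\xi/\xi}.
\]
For $u=V\,U(x-Vt)$ it becomes
\begin{equation}\label{wh}
K*U=V(U-U^2).
\end{equation}
Here a solitary wave is a solution with $V>1$ that is even, absolutely continuous, nonincreasing for $x>0$ and tends to zero, with $0<U(0)\le1/2$. It is a highest wave if $U(0)=1/2$. Highest waves exist \cite{TWW,ENW}, and the known bound on the speed is $V<2$ (see \cite{AES}).

\begin{theorem}\label{T4}
Every solitary wave of \eqref{wh} has $V\le4/3$, and the highest one is unique.
\end{theorem}

\begin{proof}
The kernel $K$ is completely monotone on $(0,\infty)$ and has integral $1$ \cite{EW}. By Bernstein's theorem, $K(x)=\int\frac\lambda2e^{-\lambda|x|}d\nu(\lambda)$ for a probability measure $\nu$ on $(0,\infty)$. Norms below are those of $L^2(\nu)$.

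Let $w$ be even and tend to zero, with $w'\in L^1$. Put $y_\lambda=\frac\lambda2e^{-\lambda|\cdot|}*w$ and $Pw(\lambda)=y_\lambda(0)$. Since $w=y_\lambda-y_\lambda''/\lambda^2$ and $y_\lambda'(0)=0$, we have $-2\int_0^\infty wy_\lambda'\,dx=y_\lambda(0)^2$. Integration in $\nu$ gives the analogue of Lemma \ref{L1}:
\begin{equation}\label{whrr}
\int Pw\,d\nu=(K*w)(0),\qquad\|Pw\|^2=-2\int_0^\infty w\,(K*w)'\,dx .
\end{equation}
For $w=U$ and $a=U(0)$, these equal $Va(1-a)$ and $Va^2(1-4a/3)$. The Cauchy--Schwarz inequality gives $V(1-a)^2\le1-4a/3\le\frac43(1-a)^2$, so $V\le4/3$.

Take two highest waves. The functions $e_j=6PU_j-1$ satisfy $\|e_j\|=1$ and $\int e_j\,d\nu=3V_j/2-1$. Put $w=U_1-U_2$, $\delta=V_1-V_2$ and $\bar V=(V_1+V_2)/2$. Then $w(0)=0$ and
\[
K*w=\bar V(1-U_1-U_2)\,w+\frac\delta2\sum_{j}(U_j-U_j^2).
\]
Use \eqref{whrr}, integrate by parts, and maximize the integrand over $w$:
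\begin{equation}\label{whc}
\|Pw\|^2=\sum_j\int_0^\infty\bigl[\delta(1-2U_j)w-\bar Vw^2\bigr]|U_j'|\,dx\le\frac{\delta^2}{12\bar V}.
\end{equation}
If $\delta=0$, the equality in \eqref{whc} forces $w^2w'=0$ almost everywhere, so $w=0$. If $\delta\ne0$, then $e_1-e_2$ and $e_1+e_2$ are nonzero and orthogonal, with squared norms at most $3\delta^2/\bar V$ and $4$. Bessel's inequality for the constant function $1$ gives
\[
1\ge\frac{(3\delta/2)^2}{3\delta^2/\bar V}+\frac{(3\bar V-2)^2}4=\frac{3\bar V}4+\frac{(3\bar V-2)^2}4,
\]
which contradicts $\bar V>1$.
\end{proof}

The proof applies unchanged to any even kernel of integral $1$ that is completely monotone on $(0,\infty)$.

\section{Discussions}

By Theorem \ref{T1}, every smooth solitary water wave lies on the branch that starts from the uniform flow, and $s$ is one-to-one on that branch. So there are no detached branches of solitary waves, and no second branch of them bifurcates from the known one. Any property proved for the whole branch by continuation now holds for all smooth solitary waves. By Plotnikov's theorem \cite{P}, the parameter $s$ cannot be replaced by $V$.

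Theorem \ref{T2} also gives a test for model equations. For
\[
\eta_t+\eta_x+\tfrac16\eta_{xxx}+(\alpha\eta+\beta\eta^2)\eta_x=0,
\]
the usual first integral, evaluated at the crest, gives $V=1+\alpha A/3+\beta A^2/6$. The substitution $\eta\to A$ misses the factors $1/3$ and $1/6$. The Gardner equation proposed in \cite{ZL} has $\alpha=1/2$ and $\beta=-3/20$. Its small solitary waves have $V^2-1\sim A/3$, which \eqref{speed} excludes for water waves. The speed law $V=1+A/2-3A^2/20$ used there requires $\alpha=3/2$ and $\beta=-9/10$.

Some questions remain. We have not proved that the amplitude alone determines the wave when $A>1/3$. At fixed amplitude, the last term of \eqref{comp} becomes too large near the highest wave. The constants in \eqref{width} and the constant $\pi/8$ are not claimed to be sharp. The argument also does not cover periodic waves, where the line beneath the trough adds a term of the opposite sign to Lemma \ref{L2}.

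\end{document}
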